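# A polynomial-time approximation scheme for fully planar edge-disjoint paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time approximation scheme for the maximum edge-disjoint paths problem when the supply graph together with the demand edges is planar. The best previously known approximation ratio was 3+ε. The scheme extends to maximum integer multiflow with arbitrary integer capacities.

## 1. Introduction

An instance consists of a supply graph G=(V,E) and a set D of demand edges on V. Parallel edges are allowed. The instance is *fully planar* if G+D is planar. A *D-cycle* is a cycle with exactly one demand edge, and a *packing* is a set of edge-disjoint D-cycles. The maximum edge-disjoint paths problem asks for a packing of maximum size, denoted OPT.

**Previous results.** The fully planar problem is NP-hard (Middendorf and Pfeiffer [MP]). The known guarantees are as follows.

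- Huang, Mari, Mathieu, Schewior and Vygen [HMMSV] gave a 32-approximation.
- Independently, Garg, Kumar and Sebő [GKS] gave a 4-approximation.
- Schlomberg, Thiele and Vygen [STV] gave a (3+ε)-approximation. To my knowledge this is the best previous ratio.
- Schlomberg [Sc] bounded the integrality gap of the natural LP by (20+√130)/9 < 3.5. This gap is at least 2 [HMMSV, GKS].

Chekuri, Naves, Poremba and Shepherd [CNPS] recently extended constant-factor guarantees to a larger class of instances.

**New results.**

**Theorem 1.** For every fixed ε>0 there is a deterministic polynomial-time algorithm that, given a fully planar instance, finds a packing of size at least (1−ε)·OPT.

**Corollary 2.** The same holds if supply and demand edges have integer capacities encoded in binary, and we seek a largest multiset of D-cycles respecting them. In particular, maximum integer multiflow has a polynomial-time approximation scheme on fully planar instances.

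The problem is NP-hard and OPT is an integer at most |D|. So there is no fully polynomial scheme unless P=NP.

**Outline.** The demand edges form a forest in the planar dual. We split this forest into O(OPT) paths, called segments, and construct packings that use only a constant number of edges from each segment.

1. A spanner of the dual graph defines a relaxed instance in which many supply edges are contracted (Section 4).
2. Packings of the above kind lift from the relaxed instance to the original one with small loss (Section 5).
3. After a few deletions, the relaxed instance consists of simple clusters attached to very few hub vertices. A configuration LP for it can be rounded with small loss (Sections 6 and 7).
4. An optimum may use many edges of one segment. The dual prices of the LP then show where the segments should be shorter, and gradient ascent finds good segments (Section 3).

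The use of dual spanners and prize-collecting clustering follows approximation schemes for planar cut problems [BHKM, KMZ]. Step 4 is a form of the round-or-cut method, with Zinkevich's analysis of online gradient ascent [Z].

## 2. Tools

Cuts of the planar dual correspond to subgraphs with all degrees even. Thus every D-cycle is a dual cut with exactly one demand edge. Conversely, every such cut contains a D-cycle through that edge.

We use the following published results.

**(T1)** [GKS] In a fully planar instance one can find in polynomial time a set F⊆E meeting all D-cycles, together with at least |F|/8 edge-disjoint supply paths, each joining the ends of some demand edge. Several paths may serve the same demand edge.

**(T2)** (Klein [K]) Given a planar graph with nonnegative edge lengths and a set of terminals, one can find in polynomial time a subgraph that preserves all terminal distances within a factor 1+ε. Its length is O_ε(1) times that of a minimum Steiner tree on the terminals.

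**(T3)** (Seymour [Se]; see [S, Chapter 29] for uncrossing and algorithms) A *T-join* is an edge set whose set of odd-degree vertices is T. A *T-cut* is a cut δ(U) with |U∩T| odd. Suppose that a T-join exists, that the edge lengths ℓ are nonnegative integers, and that every cycle has even length. If τ is the minimum length of a T-join, then there is a multiset of τ T-cuts using each edge e at most ℓ(e) times. These cuts can be chosen to come from a laminar family, and can be found in polynomial time.

**(T4)** (Robertson and Seymour [RS]) For a fixed number of prescribed pairs of ends, edge-disjoint paths can be found in polynomial time, if they exist.

**(T5)** An h-outerplanar graph has treewidth at most 3h−1 [B]. A planar graph without a g×g grid minor has a tree decomposition of width O(g), computable in polynomial time [RST, ST].

The next three lemmas are versions of known arguments. We prove the forms that we need. The first is the prize-collecting clustering of Bateni, Hajiaghayi and Marx [BHM].

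**Lemma 3.** Given a graph with node set N and weights π:N→ℚ≥0, one can find in polynomial time an edge set Z with |Z|≤2π(N) and the following property. For every connected subgraph Y there is a component of (N,Z) such that the nodes of Y outside this component have total weight at most |E(Y)|.

*Proof.* Maintain a partition of N into *cells*, initially singletons, and a forest Z, initially empty. Node v has budget π(v). A cell is *active* while one of its nodes has unspent budget. Every active cell C raises a variable y_C at unit rate, paying from the budgets of its nodes. When Σ_{C: e∈δ(C)} y_C reaches 1 for an edge e between two current cells, add e to Z and merge the two cells. Stop when all budgets are spent.

Call a past or present cell *dead* if it was inactive at some moment of its existence. As long as exactly one edge of Z leaves some dead cell, delete that edge.

For any moment of the growth process, contracting the cells of that moment in the final Z gives a forest with no inactive leaf. Hence the degrees of the active cells sum to at most twice their number. Integrating over time gives

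|Z| = Σ_C y_C·|δ(C)∩Z| ≤ 2Σ_C y_C = 2π(N).

Call a dead cell *closed* if no edge of the final Z leaves it. The final cells are closed. Two nodes that belong to exactly the same closed cells are connected in Z. Indeed, they were joined by a path before the deletions, and the first deletion on that path would have produced a closed cell separating them.

Let N_Y be the set of nodes of Y that lie in some closed cell not containing all of Y. By the previous paragraph, the other nodes of Y lie in one component of (N,Z). A node v∈N_Y spent its entire budget on cells that contain v but not all of Y. Some edge of Y leaves each such cell. Therefore π(N_Y) ≤ Σ_{e∈E(Y)} Σ_{C: e∈δ(C)} y_C ≤ |E(Y)|. ∎

The second lemma follows Fomin, Lokshtanov, Raman and Saurabh [FLRS].

**Lemma 4.** For all t≥1 and δ>0 there is a positive integer r(t,δ) with the following property. Given a planar graph I and a vertex set W such that I−W has treewidth at most t, one can find in polynomial time a vertex set X with |X|≤δ|W| such that every component of I−X contains at most r(t,δ) vertices of W.

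*Proof.* A subgraph with w≥1 vertices of W has no grid minor of side (t+2)(⌊√w⌋+1). Otherwise the model of some (t+2)×(t+2) subgrid would avoid W. By (T5), we can therefore delete O(t√w) vertices from this subgraph so that each remaining component has at most w/2 vertices of W.

Do this repeatedly to components with w>r, charging O(t/√w) to each of their vertices in W. The total charge on one vertex is bounded by a geometric series with sum O(t/√r). This is at most δ for large r. ∎

The third is a rerouting lemma in the style of Conforti, Hassin and Ravi [CHR].

**Lemma 5.** Let A_1,…,A_p be edge-disjoint paths. Let Q_1,…,Q_q be edge-disjoint paths starting at a common vertex u. In polynomial time one can find edge-disjoint paths with the same ends as A_1,…,A_p that use only edges of the two families and share edges with at most 2p of the Q_i.

*Proof.* We maintain p edge-disjoint trails. The j-th trail is either *intact*, that is, equal to A_j, or *split*. A split trail consists of four parts:

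1. an initial part of A_j;
2. an initial part of some Q_i, traversed backwards to u;
3. an initial part of another Q_i;
4. a final part of A_j.

These two paths Q_i are *assigned* to the trail, and no path is assigned twice. Edges of intact trails and of parts 1 and 4 are *old*. If an unassigned Q_i contains a used edge, call its first used edge its *contact*. Contacts are old edges.

Apply the following steps as long as possible.

- Suppose the contact e of Q_i lies in part 1 of a split trail. Let z be the end of e that the trail reaches first. End part 1 at z, and replace part 2 by the subpath of Q_i from z to u. Assign Q_i in place of the path previously used for part 2. Treat contacts in part 4 symmetrically.
- Suppose an intact trail contains two contacts. Split it, using the same operation at the earlier contact and the symmetric operation at the later one.

An inserted subpath consists of previously unused edges and possibly the contact, which has just been removed from the old part. So we still have edge-disjoint trails. Each step decreases the number of old edges.

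At the end, every Q_i with a used edge is assigned, or has its contact on an intact trail. There are two assigned paths per split trail and at most one contact per intact trail. Finally, shortcut the trails to paths. ∎

## 3. Segments and the outer loop

Assume that 1/ε is an integer, at least 2. We will obtain a packing of size at least (1−256ε)·OPT, which suffices after rescaling ε.

Discard demands whose ends lie in different components of G, and treat the components separately. So G is connected, and we may assume D≠∅. Replace each demand edge st by a supply edge ss′ and a demand edge s′t, where s′ is a new vertex. This preserves planarity and OPT. It also forces the paths in (T1) to serve distinct demands. Hence (T1) gives a set F⊆E meeting all D-cycles such that k:=|F| satisfies

1 ≤ OPT ≤ k ≤ 8·OPT.

Let Γ be the planar dual of G+D. We call its vertices *nodes* and identify edges with their duals. Let R be the set of nodes incident with demand edges.

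Since G is connected, D contains no nonempty cut of G+D. So (R,D) is a forest in Γ. The ends of each demand edge lie in different components of G−F, and therefore

> (∗) every demand edge lies on a cycle of Γ contained in D∪F.

In particular, every leaf of (R,D) is incident with an edge of F. The forest thus has at most 2k leaves and at most k components. Splitting it at its nodes of degree at least three gives at most 4k paths.

Let Ω={x∈[0,1]^D : x(D)≤k}. Given x∈Ω, cut each of these paths greedily into maximal consecutive subpaths P with x(P)≤1. These subpaths are the *segments*, and 𝒫 denotes the set of segments. Two consecutive segments of a path have total weight greater than 1. Hence

|𝒫| ≤ 4k+2x(D) ≤ 6k.

The *load* of a packing on a segment P is the number of its demand edges in P.

Fix an optimal packing, and let o∈Ω be the incidence vector of its demand edges. The vector o is used only in the analysis.

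**Proposition 6.** For every integer b≥2 there is an integer b⁺>b, depending only on b and ε, with the following property. Given x∈Ω, one can compute in polynomial time (for fixed b and ε) a packing 𝒜 and a vector c∈[0,1]^D such that

OPT ≤ |𝒜| + 30εk + c·(o−x) + med_b,

where med_b is the sum of o(P) over the segments with b≤o(P)<b⁺. The bit size of c is polynomial in the size of the instance, independently of x.

**Proof of Theorem 1 from Proposition 6.** Put b_1=2 and b_{i+1}=b_i⁺. Given x, apply the proposition for b_1,…,b_{1/ε}. Let 𝒜(x) be the largest packing found and c(x) the average of the vectors found. The segments depend only on x, and the intervals [b_i,b_i⁺) are disjoint. So the terms med_{b_i} sum to at most k. Averaging gives

OPT ≤ |𝒜(x)| + 31εk + c(x)·(o−x).  (1)

Put ξ=ε/|D| and n=|D|/ε². Let x_1=0, and let x_{i+1} be the Euclidean projection of x_i+ξc(x_i) onto Ω. Since o∈Ω,

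‖x_{i+1}−o‖² ≤ ‖x_i−o‖² − 2ξ·c(x_i)·(o−x_i) + ξ²|D|.

Summing, and using ‖o‖²≤k, we obtain

(1/n) Σ_{i=1}^n c(x_i)·(o−x_i) ≤ k/(2ξn) + ξ|D|/2 ≤ εk.

By (1), the largest of the packings 𝒜(x_i) has size at least OPT−32εk ≥ (1−256ε)·OPT.

The projection subtracts a common number from all coordinates and truncates them to [0,1]. It is computable in polynomial time and multiplies a common denominator by at most |D|. So all numbers have polynomial bit size. ∎

Sections 4–7 prove Proposition 6. Fix x and b. From now on a *constant* depends only on b and ε.

## 4. The relaxed instance

**Groups.** Call the components of (V(Γ),D∪F) *atoms*. Let s(A) be the number of segments in atom A. Contract every atom, give it weight π(A)=2b·s(A)/ε, and apply Lemma 3. This gives Z⊆E with |Z|≤24bk/ε.

The components of (V(Γ),D∪F∪Z) that contain demand edges are the *groups*. Write D_i, F_i, Z_i, R_i for the parts of D, F, Z, R in group i, and s_i for its number of segments. Let Γ_i arise from Γ by contracting D∖D_i. No node of group i is involved in this contraction.

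**Spanners.** Form an auxiliary plane graph from Γ_i by contracting, in every segment of group i, all edges except the first and the last. The images of R_i are its terminals. Give each edge the length

1 + b·(number of its ends that are terminals).

The image of D_i∪F_i∪Z_i connects the terminals and has length at most (2b+1)(2s_i+|F_i|+|Z_i|).

Apply (T2), and keep the component of the spanner that contains the terminals. Let S_i consist of its supply edges together with F_i∪Z_i. Then D_i∪S_i is connected in Γ_i, and

Σ_i |S_i| ≤ ak

for a constant a.

Put L=4b/ε. Let Λ_i be the subgraph of Γ_i induced by the nodes that are incident with S_i or within L edges of R_i. It is connected and contains D_i∪S_i.

A walk in Γ_i is *clean* if it uses only supply edges, its ends lie in R_i, and none of its inner nodes lies in R_i.

**Lemma 7.** Let J⊆D contain at most b edges of each segment. Define the *cost* of a walk as its number of edges in E∪J, counted with multiplicity. Suppose u,v∈R_i are joined by a clean walk with λ edges. Then Λ_i contains a u–v walk of cost at most (1+2ε)λ. If λ≤L, it contains one of cost at most λ.

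*Proof.* If λ≤L, the clean walk itself lies in Λ_i.

Otherwise, its image in the auxiliary graph has length λ+2b. So the spanner has a path of length at most (1+ε)(λ+2b) between the images of u and v. Turn it into a u–v walk in D_i∪S_i by inserting a subpath of a segment at each contracted node. Each insertion costs at most b, and this is covered by the extra length b of an incident edge of the path. If the path has no edges, the total cost is at most b. In either case the cost is at most

(1+ε)(λ+2b) ≤ (1+ε)λ+4b ≤ (1+2ε)λ. ∎

The *relaxed instance* G′+D is the disjoint union of the planar duals of the graphs Λ_i. A supply edge that occurs in several Λ_i gives distinct edges of G′. Each demand edge occurs exactly once. Let S⊆E(G′) be the disjoint union of the S_i.

**Lemma 8.**

(a) The relaxed instance has a packing whose demand edges have incidence vector o.

(b) Every D-cycle of the relaxed instance meets S, and every packing in it has size at most k.

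(c) G′−S has treewidth at most 3L+2.

(d) For any X⊆V(G′), one can find at most (2L+1)|X| edges whose deletion from G′−S puts the vertices of X into distinct components.

*Proof.* (a) A cycle of the optimal packing with demand edge e∈D_i is a cut of Γ that avoids D∖D_i. So it is a cut of Γ_i. Its restriction to Λ_i is a cut whose only demand edge is e. This cut contains a D-cycle of the relaxed instance through e. The resulting cycles are edge-disjoint.

(b) For e∈D_i, the cycle in (∗) lies in D_i∪F_i and is a cycle of Λ_i. A D-cycle through e is a cut of Λ_i, so it meets that cycle in a second edge. This edge belongs to F_i⊆S_i. Finally, Σ|F_i|≤k.

(c) Deleting D_i∪S_i from the dual of Λ_i merges into one face all the faces that correspond to nodes of the connected graph D_i∪S_i. Take this as the outer face. Every face is now at dual distance at most L from the outer face. Deleting the vertices of the outer face lowers this bound by one. So the graph is (L+1)-outerplanar, and (T5) applies.

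(d) The bound L on dual distances is inherited by subgraphs. In a connected subgraph, take a breadth-first tree of the dual rooted at the outer face. The remaining edges form a spanning tree of the subgraph. Its fundamental cuts are the fundamental cycles of the dual tree, so each has at most 2L+1 edges. Thus any two vertices can be separated by deleting at most 2L+1 edges. Repeat this at most |X| times. ∎

## 5. Lifting a packing

**Lemma 9.** Given a packing of the relaxed instance with load at most b on every segment, one can compute in polynomial time a packing of the original instance that has at most 23εk fewer cycles.

*Proof.* Let J be the set of demand edges of the given packing. By Lemma 8(b), |J|≤k.

**Step 1: a graph with even cycles.** The cycles of the packing with demand edge in D_i are disjoint cuts of Λ_i. For u,v∈R_i, let μ(u,v) be the number of these cuts that separate u and v. Since the cuts are disjoint subsets of E∪J, the number μ(u,v) is at most the cost of any u–v walk in Λ_i.

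Choose a side of each of these cuts. For u∈R_i, let σ(u) be the parity of the number of chosen sides containing u. Then

μ(u,v) ≡ σ(u)+σ(v) (mod 2).

Doing this for all groups defines σ on R. A demand edge has ends with different values of σ exactly when it belongs to J.

Call the components of (R,D∖J) *blobs*. The values of σ and μ depend only on the blobs of their arguments. There are at most |J|+k≤2k blobs. An atom A contains at most (b+1)s(A)≤επ(A) blobs.

Define a graph B on the blobs, with edge lengths ℓ.

- Every edge of J is an edge of B, of length 1.
- Suppose distinct blobs p,p′ are joined in Γ by a path of supply edges with no inner node in R. Then B has an edge e=pp′, called a *link*. Fix a shortest such path and let λ(e) be its number of edges. Choose ℓ(e)∈{λ(e)−1, λ(e)} with ℓ(e)≡σ(p)+σ(p′) (mod 2).

All lengths are nonnegative integers, and every cycle of B has even length.

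**Step 2: an inequality for cycles.** We claim that every cycle C of B satisfies

|C∩J| − ℓ(C∖J) ≤ 5ε·λ(C∖J).  (2)

After the atoms are contracted, the paths of the links of C form a connected subgraph with at most λ(C∖J) edges. This subgraph contains the atoms of all blobs of C. By Lemma 3, all but at most ε·λ(C∖J) blobs of C lie in one component of (V(Γ),D∪F∪Z). We may assume that this component is a group i containing a blob of C: if it contains no blob of C, the same bound holds for any group that does. Call the blobs outside group i *foreign*.

Cut C at its non-foreign blobs. Some of the pieces are single edges of J∩D_i. Call the other pieces *arcs*. The two ends of an arc may coincide. For an arc α we write:

- f_α for its number of foreign blobs, so that it has f_α+1 edges;
- j_α for its number of edges in J;
- λ_α and ℓ_α for the sums of λ and ℓ over its links;
- μ_α for the value of μ on its two ends.

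Each edge of C∩J∩D_i belongs to its own cut of the packing, and that cut contains no other demand edge. As we go around the non-foreign blobs of C, this cut must therefore also separate the ends of some arc. Hence

|C∩J| ≤ Σ_α (μ_α+j_α).  (3)

All demand edges outside group i are contracted in Γ_i. So the link paths of an arc α concatenate to a clean walk with λ_α edges, and Lemma 7 applies. We show that

μ_α+j_α ≤ ℓ_α+3ελ_α+2f_α.  (4)

- If f_α=0 and λ_α≤L, the arc is a single link and μ_α≤λ_α. Since μ_α and ℓ_α have the same parity, μ_α≤ℓ_α.
- If f_α=0 and λ_α>L, the arc is again a single link, and μ_α ≤ (1+2ε)λ_α ≤ ℓ_α+1+2ελ_α ≤ ℓ_α+3ελ_α.
- If f_α≥1, each edge of the arc contributes at most 1 to j_α+λ_α−ℓ_α. This quantity is thus at most f_α+1≤2f_α. Also μ_α≤(1+2ε)λ_α.

Now (2) follows from (3), (4) and Σ_α f_α≤ε·λ(C∖J).

**Step 3: packing cuts in B.** Let T be the set of blobs of odd degree in J. Let J′ be a minimum-length T-join of B, chosen to be acyclic, and let τ=ℓ(J′). Then τ≤|J|≤k and |J′|≤2k, so λ(J′∖J)≤3k. Decompose J△J′ into cycles and sum (2) over them. This gives

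|J|−τ ≤ 15εk.

By (T3), we find τ laminar T-cuts of B that use each edge e at most ℓ(e) times. Each contains an odd number of edges of J. If n_1 of them contain exactly one, then n_1+3(τ−n_1)≤|J|. Therefore

n_1 ≥ (3τ−|J|)/2 ≥ |J|−23εk.

Keep only these n_1 cuts.

**Step 4: extending the cuts to Γ.** Represent the laminar family by a tree 𝒯 with n_1 edges and a map φ:R→V(𝒯). The distance d_𝒯(φ(u),φ(v)) is the number of kept cuts separating the blobs of u and v. Each tree edge is the image of exactly one demand edge. Every other demand edge has both ends mapped to the same vertex.

Let d_E be the distance in Γ using only supply edges; it may be infinite. Split a supply path between two nodes of R at all its nodes in R. Each piece either has both ends in one blob, or joins the ends of a link e and has at least λ(e)≥ℓ(e) edges. Hence

d_𝒯(φ(u),φ(v)) ≤ d_E(u,v)  (5)

for all u,v∈R.

Extend φ to the remaining nodes one at a time, preserving (5). For a new node z, consider the balls in 𝒯 with centre φ(u) and radius d_E(u,z), over all nodes u already mapped. By (5) and the triangle inequality, any two of these balls share a vertex. Pairwise intersecting subtrees of a tree have a common vertex. Choose such a vertex as φ(z).

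Now every edge of Γ is mapped to a vertex or an edge of 𝒯. The edges mapped to a given tree edge form a cut of Γ with exactly one demand edge. These n_1 cuts are disjoint, and each contains a D-cycle of G+D. ∎

## 6. Hubs and clusters

This section and the next work in the relaxed instance.

Call the supply edges of G′ and the segments *items*. Let I be the bipartite graph on V(G′) and the items in which a supply edge is adjacent to its ends, and a segment is adjacent to the ends of all its demand edges.

The graph I is planar. To see this, subdivide every edge of G′+D. Two consecutive edges of a segment lie on a common face, and no other demand edge lies on that face. Join their subdivision vertices inside that face, and then contract all these new edges.

By Lemma 8(c), the graph I−(S∪𝒫) has treewidth at most t:=3L+2.

### Nested separators

Put m=⌈2(a+1)/ε⌉ and η_m=ε/(2L+1). For j=m,…,1, define the constants

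r_j = r(t, η_j/(2(a+7))),  η_{j−1} = min{ η_j/2, ε/(6b·r_j) },

where r(·,·) is from Lemma 4.

We construct sets ∅=X_0⊆X_1⊆…⊆X_m⊆V(I) with |X_j|≤η_j·k. Given X_j, Lemma 8(d) yields a set M_j⊇S of at most (a+1)k supply edges such that the vertices of X_j∩V(G′) lie in distinct components of G′−M_j.

If j<m, apply Lemma 4 to I with W=M_j∪𝒫 and δ=η_{j+1}/(2(a+7)). Add the resulting set to X_j to obtain X_{j+1}. Since |W|≤(a+7)k, we have |X_{j+1}|≤η_{j+1}k. Every component of I−X_{j+1} contains at most r_{j+1} items of M_j∪𝒫.

For v∈X_m∩V(G′), let d(v) be the number of edges of M_m with an end in the component of v in G′−M_m. The supply path of any D-cycle through v meets S⊆M_m, so it contains one of these d(v) edges. Thus at most d(v) cycles of a packing pass through v.

The numbers d(v) sum to at most 2(a+1)k. Choose j∈{1,…,m} such that their sum over (X_j∖X_{j−1})∩V(G′) is at most εk.

Put r=r_j and M=M_{j−1}. The vertices of U=X_{j−1}∩V(G′) are the *hubs*. The components of I−X_j are the *clusters*. We have:

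- |U| ≤ εk/(6br);
- each cluster contains at most r items of M∪𝒫;
- every D-cycle, and every supply path between distinct hubs, meets M.

### Deletions

First delete from G′+D the vertices in X_j∖X_{j−1}, the supply edges in X_j, and the demand edges of the segments in X_j.

For a cluster K, let G_K be formed by the surviving supply edges in K and the surviving demand edges of segments in K. These graphs partition the surviving edges. Every vertex of G_K lies in K or is a hub adjacent to K. So different graphs G_K share only hubs. Consequently:

> (∗∗) A surviving cycle that is not contained in one G_K has at least two hubs. Cutting it at its hubs gives paths between distinct hubs, each contained in one G_K.

Next delete the edges of G_K for every cluster K adjacent to at least three hubs. If there are n′ such clusters, then contracting them in I gives a simple bipartite planar graph on them and U. Hence 3n′≤2(n′+|U|), that is, n′≤2|U|.

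Let 𝒫_0 consist of the segments in X_j and the segments in these clusters. Then

|𝒫_0| ≤ εk+2|U|r ≤ 2εk.  (6)

**Lemma 10.** In any packing, the deletions destroy at most 3εk cycles whose demand edge is not in a segment of 𝒫_0.

*Proof.* The deleted vertices destroy at most εk cycles, by the choice of j. The supply edges in X_j destroy at most |X_j|≤εk. By (∗∗), any other such destroyed cycle contains a supply path between two hubs inside a deleted cluster. So it uses an edge of M in that cluster. There are at most 2|U|r≤εk such edges. ∎

From now on we consider only the remaining clusters. Let H be the simple graph on U with an edge uv whenever some cluster is adjacent to both u and v. We say that such a cluster is *at* uv. The graph H is a minor of I, so |E(H)|≤3|U|.

### Configurations

A cluster K has up to three kinds of *pieces*. The last two are defined only if K is at an edge uv of H.

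- An *internal cycle* is a D-cycle in G_K.
- A *connector* is a u–v supply path in G_K.
- A *request* is a demand edge of G_K with two edge-disjoint supply paths in G_K. One path joins an end of the demand edge to u, and the other joins its other end to v. The paths may be trivial.

A *configuration* is a set of edge-disjoint pieces. Its *type* (α,β,γ) lists its numbers of internal cycles, connectors and requests. It is *light* if it uses at most b−1 edges of each segment.

Internal cycles and connectors meet M, so α+β≤r. A light configuration has γ≤(b−1)r, and hence at most br pieces. We can compute all types of light configurations, with one configuration of each type, in polynomial time. To do so, enumerate the demand edges used, their roles and orientations, and the number of connectors. Then apply (T4).

Call a segment in a cluster *rich* if there are 14br edge-disjoint requests whose demand edges belong to it. This can be tested in the same way.

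**Lemma 11.** Given a light configuration of K of type (α,β,γ) and a set 𝒬 of rich segments of K, one can compute a configuration of type (α,β,γ+|𝒬|) that uses at most b edges of each segment.

*Proof.* Add one request for each P∈𝒬 in turn. At every stage there are at most (b+1)r pieces, containing p≤2(b+1)r≤3br supply paths in total.

Take 14br edge-disjoint requests for P. Apply Lemma 5 to the current supply paths and the paths of these requests that end at u. Apply it again with the paths that end at v. The second application introduces no new edges of the paths ending at u. So the rerouted paths share edges with at most 4p≤12br of the requests.

At most b−1 further requests have a demand edge that is already in use. Some request therefore remains, and we add it. ∎

## 7. The linear program and the proof of Proposition 6

Let w assign a nonnegative number w_P to each rich segment. We use the following variables:

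- z_{Kθ} for every cluster K and every type θ=(α_θ,β_θ,γ_θ) of a light configuration of K;
- y_P for every rich segment P;
- f_Q for every path Q in H whose two ends are adjacent in H.

Let Φ(w) be the maximum of

Σ_{K,θ} α_θ z_{Kθ} + Σ_Q f_Q

subject to z≥0, f≥0, 0≤y_P≤w_P, and

Σ_θ z_{Kθ} = 1 for every cluster K,

Σ_{Q∋h} f_Q ≤ Σ_{K at h} Σ_θ β_θ z_{Kθ} for every h∈E(H),  (7)

Σ_{Q joining the ends of h} f_Q ≤ Σ_{K at h} ( Σ_θ γ_θ z_{Kθ} + Σ_{rich P in K} y_P ) for every h∈E(H).  (8)

The usual arc formulation of multicommodity flow gives an equivalent LP of polynomial size. Write **1** for the all-ones vector.

**Lemma 12.** One can compute in polynomial time a packing of the relaxed instance with size at least Φ(**1**)−εk and load at most b on every segment.

*Proof.* Solve the LP for w=**1** and decompose the flow into polynomially many paths. Restrict the LP to those paths and take an optimal vertex solution.

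Let n_f be the number of positive f_Q, and n_y the number of y_P strictly between 0 and 1. Let n_z be the number of clusters with at least two positive z_{Kθ}. The perturbations that preserve the tight variable bounds and the cluster equations form a space of dimension at least n_f+n_y+n_z. At a vertex this dimension is at most the number of constraints (7) and (8). Thus

n_f+n_y+n_z ≤ 2|E(H)| ≤ 6|U|.

Round f and y down, and give each of these n_z clusters the empty configuration. The decrease of the objective, plus the total decrease of the right-hand sides of (7) and (8), is at most

n_f+n_y+br·n_z ≤ 6br|U| ≤ εk.

All variables are now integral. Restore (7) and (8) by removing at most one unit of flow per unit of violation. This gives an integral feasible solution of value at least Φ(**1**)−εk.

In each cluster, take a light configuration of the chosen type. Use Lemma 11 to add a request for every P with y_P=1.

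To each unit of f_Q, allocate one connector for each edge of Q and one request between the ends of Q. Constraints (7) and (8) allow this without reusing any piece. The allocated supply paths form a walk between the ends of the request's demand edge, so they yield a D-cycle. These cycles and the internal cycles form the required packing. ∎

Define the constant

b⁺ = 15b·max{r_1,…,r_m}/ε.

Let w° be given by w°_P=o(P) for every rich segment P.

**Lemma 13.** OPT ≤ Φ(w°) + Σ_{P∈𝒫_0} o(P) + med_b + 4εk.

*Proof.* Start with the packing of Lemma 8(a). Remove the cycles destroyed by the deletions. By Lemma 10 there are at most Σ_{P∈𝒫_0} o(P)+3εk of them. Also remove the at most med_b cycles whose demand edge lies in a segment with b≤o(P)<b⁺.

By (∗∗), each remaining cycle is internal to a cluster, or consists of one request and some connectors. In the second case the connectors trace a path of H between the two hubs of the request.

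Call a segment *heavy* if o(P)≥b⁺. There are at most k/b⁺ heavy segments. For each heavy P, remove the at most r internal cycles with demand edge in P. If P is not rich, also remove the other cycles with demand edge in P. They give edge-disjoint requests, so there are fewer than 14br of them. In total this step removes at most 15br·k/b⁺≤εk cycles.

In each cluster, the remaining pieces other than the requests in heavy segments form a light configuration. Set z according to its type. For each heavy rich P, let y_P≤o(P) be its number of remaining requests, and set the other y_P to zero. Let f_Q count the remaining non-internal cycles whose connectors trace Q. This solution is feasible for w°, and its value is the number of remaining cycles. ∎

**Proof of Proposition 6.** By Lemmas 12 and 9, we can compute a packing 𝒜 of the original instance with

|𝒜| ≥ Φ(**1**)−24εk.  (9)

Take a basic optimal dual solution of the polynomial-size LP for w=**1**. Let c_P≥0 be the multiplier of the constraint y_P≤1. Weak duality gives, for every w≥0,

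Φ(w) ≤ Φ(**1**) + Σ_{P rich} c_P(w_P−1).  (10)

Changing a single w_P from 1 to 0 lowers the optimum by at most 1, because we can set y_P=0 and remove at most one unit of flow. So (10) implies c_P≤1.

Put c_P=1 for P∈𝒫_0, and c_P=0 for every other segment that is not rich. Define c∈[0,1]^D by c_e=c_P for e∈P. The LP has polynomial size and bounded integer coefficients, so c has polynomial bit size independently of x.

Combining Lemma 13 with (10), (6) and (9) gives

OPT ≤ Φ(**1**) + Σ_{P∈𝒫} c_P(o(P)−1) + |𝒫_0| + med_b + 4εk

  ≤ |𝒜| + Σ_{P∈𝒫} c_P(o(P)−1) + med_b + 30εk.

Finally, x(P)≤1 and c_P≥0 for every segment, so

Σ_{P∈𝒫} c_P(o(P)−1) ≤ c·(o−x).

This proves Proposition 6 and completes the proof of Theorem 1. ∎

## 8. Capacities

**Proof of Corollary 2.** Let n=|E|+|D|. Solve the fractional packing problem as a multicommodity flow LP. Take an optimal basic solution, which is supported on at most n D-cycles.

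If its value is at least n/ε, round it down. This loses at most n, which is at most an ε fraction of the fractional optimum.

Otherwise, truncating all capacities at ⌈n/ε⌉ does not change the integer optimum. Replace every edge by as many parallel copies as its capacity. The result is a fully planar instance of polynomial size, and Theorem 1 applies.

Maximum integer multiflow is the special case in which every demand edge has capacity equal to the total supply capacity. ∎

The exponent of the running time grows very rapidly with 1/ε. The proof does not give a running time of the form f(ε)·n^{O(1)}, and it does not cover weighted demands or vertex-disjoint paths.
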